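\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsfonts,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\ip}[1]{\langle #1 \rangle}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Localization for periodically driven random chains]{Localization for periodically driven\\ random chains at all frequencies}
\author{Claude}
\date{Autonomous unpublished manuscript}

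\begin{abstract}
We consider one-dimensional tight-binding models with a static random potential and an arbitrary bounded time-periodic drive. For single-site densities bounded by a multiple of the Cauchy density, we prove exponential dynamical localization and pure point Floquet spectrum at every frequency, every amplitude and every non-zero disorder strength. It follows that a disordered Thouless pump of finite period transports only a bounded total charge, and that the driven isotropic XY chain in random field obeys a zero-velocity Lieb-Robinson bound.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction} \label{sec:intro}

In one dimension an arbitrarily weak random potential localizes a quantum particle at all energies. For the Anderson model on $\Z$ this goes back to Kunz and Souillard \cite{KS}. It was later extended to singular distributions \cite{CKM}, to strips \cite{KLS}, and to more general block Jacobi matrices, e.g.\ \cite{CS, MS}. All of these results concern Hamiltonians which do not depend on time.

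We ask whether localization persists when the chain is {\it driven periodically}, for example by an alternating electric field or by a modulation of the hopping amplitudes. Energy is then no longer conserved. A slow drive produces a large number of level crossings in each period, and at each of them the particle may move to a new localization center. For interacting chains this mechanism is expected to destroy localization at low frequency \cite{ADH}. Without interaction, the physics literature contains both answers. Agarwal, Ganeshan and Bhatt \cite{AGB} argue that a driven one-dimensional Anderson insulator stays localized. For a slowly driven Thouless pump \cite{Thouless} with on-site disorder, Wauters et al.\ \cite{Wauters} report a transition to extended Floquet states, with continuous spectrum and a steady current. The later numerical work \cite{GTFA} indicates that the pump breaks down in long enough chains.

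The rigorous results known to us are perturbative. Soffer and Wang \cite{SW} prove that localization at {\it large disorder} is stable under periodic perturbations which are localized in space, and Bourgain and Wang \cite{BW} treat quasi-periodic perturbations of this kind. Closest to our work is the paper of Ducatez and Huveneers \cite{DH}, where the drive acts on every site. They prove localization at large disorder and for frequencies {\it above a threshold}. These results hold in any dimension. In one dimension, localization at any disorder is known for the unitary Anderson model \cite{HJS}, a band matrix multiplied by independent random phases, and spectral localization has recently been shown for static models with power-law hopping and diagonal disorder \cite{JS}. The evolution of a driven chain over one period belongs to neither class. In general it has infinite range, and each of its matrix elements depends on all the random variables.

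Our goal is to settle the one-dimensional question. Under a regularity condition on the single-site distributions, we show that {\it every} bounded periodic drive of finite range leaves the chain exponentially localized. We also show that regularity cannot simply be dropped, and that the localization length can grow faster than any power of the period.

The starting point is the paper \cite{CS} by Chapman and Stolz on the anisotropic XY chain in random field. They write the effective Hamiltonian as a block Jacobi matrix with a single random number $\nu$ per block. This number enters the transfer matrix only through a unipotent factor. After passing to the Zariski closure of the F\"urstenberg group, as in \cite{GM}, that factor can be used for {\it all} $\nu$, far outside the support of the distribution. In this way very little randomness controls all channels.

A driven chain also leads to a block Jacobi matrix with few random parameters per block. However, the blocks are infinite-dimensional and unbounded, so the theory of matrix groups behind such proofs (see the survey \cite{Boumaza}) is not available. We keep the idea of continuing a property beyond the support of the distribution, and replace polynomials by bounded holomorphic functions. This lets us move the random parameters of one block all the way to $-i\infty$, where they cut the chain in two.

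Section~\ref{sec:model} describes the model and contains our main result, Theorem~\ref{thm:main}. An outline of the remaining sections is given there.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Driven chains and the main result} \label{sec:model}

Fix $\ell\in\N$ and $a,b\ge1$. On $\ell^2(\Z;\C^\ell)$ let $H(t)=A(t)+V$, where
\begin{equation}\label{eq:model}
\begin{split}
(A(t)u)(n)&=S_{n-1}(t)^*u(n-1)+W_n(t)u(n)+S_n(t)u(n+1),\\
(Vu)(n)&=V_nu(n),\qquad V_n=\diag(\omega_{n,1},\ldots,\omega_{n,\ell}).
\end{split}
\end{equation}
The $\ell\times\ell$ matrices $S_n(t)$ and $W_n(t)=W_n(t)^*$ are non-random and measurable in $t$, with
\begin{equation}\label{eq:bounded}
\|S_n(t)\|\le a,\qquad \|W_n(t)\|\le a\qquad\text{for all $n$ and $t$.}
\end{equation}
They may depend on $n$ in any way, and $S_n(t)$ need not be invertible. By grouping sites into blocks, this covers hopping of finite range as well as strips. We assume that
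\begin{equation}\label{eq:density}
\text{the $\omega_{n,\alpha}$ are independent, with densities }\ \rho_{n,\alpha}(x)\le\frac{b}{\pi(1+x^2)}.
\end{equation}
Every bounded density of compact support, every Gaussian and every Cauchy density satisfies this for some $b$. Weak disorder corresponds to large $b$. We write $\omega_n=(\omega_{n,1},\ldots,\omega_{n,\ell})$.

For a finite or infinite interval $\Lambda\subset\Z$, let $H_\Lambda(t)$ be the restriction of $H(t)$ to $\ell^2(\Lambda;\C^\ell)$. Its propagator $U_\Lambda(t,s)$, which solves $i\partial_tU_\Lambda=H_\Lambda(t)U_\Lambda$ with $U_\Lambda(s,s)=I$, is defined by the Dyson series in $A$ around $e^{-i(t-s)V}$. Let $P_ju=u(j)$.

\begin{thm}\label{thm:main}
Assume \eqref{eq:bounded} and \eqref{eq:density}, and let $A(t+T)=A(t)$ for some $T>0$. There is $p=p(\ell,a,b)<\infty$ such that, with $\xi=\exp((2+T)^p)$,
\begin{equation}\label{eq:DL}
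\E\left(\sup_{t,s\in\R}\|P_jU_\Lambda(t,s)P_k^*\|\right)\le 2e^{-|j-k|/\xi}
\end{equation}
for all intervals $\Lambda\subset\Z$ and all $j,k\in\Lambda$. Almost surely, the Floquet operator $U_\Lambda(T,0)$ has an orthonormal basis of exponentially decaying eigenvectors.
\end{thm}

Some comments are in order. First, $\xi$ depends on the drive only through $a$ and $T$. Thus the drive may itself be random, as long as it is independent of $V$.

Second, on-site terms need not be bounded. Suppose that real, $T$-periodic, locally integrable functions $w_{n,\alpha}(t)$ are added to the diagonal, and assume without loss that $T\ge2$. Choose constants $|w'_{n,\alpha}|\le\pi/T$ with $\int_0^T(w_{n,\alpha}-w'_{n,\alpha})\,dt\in2\pi\Z$. The periodic gauge transformation $\exp(i\int_0^t(w_{n,\alpha}-w'_{n,\alpha}))$ replaces $w$ by $w'$ and does not change the norms in \eqref{eq:bounded} and \eqref{eq:DL}. So the theorem applies with $a+2$ in place of $a$. In particular, it covers the Anderson model in a uniform alternating field, $w_n(t)=Fn\cos(2\pi t/T)$, with a bound independent of $F$.

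Third, the rapid growth of $\xi$ is not an artifact of the proof. In Section~\ref{sec:slow} we construct drives, with $\ell,a,b$ fixed and $T$ arbitrarily large, for which \eqref{eq:DL} requires $\xi\ge\exp(T^{2/3})$. Also, in contrast to the static case, the theorem is false for Bernoulli distributions, see Section~\ref{sec:other}.

The rest of the paper is arranged as follows. Section~\ref{sec:quasi} introduces the block Jacobi matrix associated with \eqref{eq:model}. Sections~\ref{sec:apriori} to \ref{sec:app} prove Theorem~\ref{thm:main}, within the framework of the fractional moment method \cite{AM}. In Section~\ref{sec:apriori} we bound fractional moments of Hilbert-Schmidt norms of the Green function. In Section~\ref{sec:DL} we show that localization follows once such a moment is small on one length scale. The main step is the verification of this criterion in Section~\ref{sec:app}. There we also show that the same argument gives a sub-ballistic transport bound for drives with {\it arbitrary} time dependence. Section~\ref{sec:XY} contains the consequences for charge pumps and spin chains.

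%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The quasi-energy operator and its basic properties} \label{sec:quasi}

We may replace $T$ by its smallest integer multiple which is at least $2$. So let $T\ge2$ and $\Omega=2\pi/T$. Throughout, $C$ denotes constants depending only on $\ell,a,b$. The letter $K$ denotes constants of the form $T^p$, where $p\ge1$ depends only on $\ell,a,b$. Both may change from line to line. Inner products are linear in the second argument, and $\|\cdot\|_2$ is the Hilbert-Schmidt norm.

Since $A(t)$ is block tridiagonal with norm at most $3a$, the Dyson series gives
\begin{equation}\label{eq:cone}
\|P_jU_\Lambda(t,s)P_k^*\|\le\sum_{m\ge|j-k|}\frac{(3a|t-s|)^m}{m!}\le e^{9a|t-s|-|j-k|}.
\end{equation}
It also shows that $P_jU_{\Lambda'}(t,s)P_k^*\to P_jU_\Lambda(t,s)P_k^*$ as finite intervals $\Lambda'$ increase to $\Lambda$. By Fatou's lemma it suffices to prove \eqref{eq:DL} for finite $\Lambda$, and intervals will be finite unless stated otherwise.

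Let $\hh=L^2(\R/T\Z,dt/T;\C^\ell)$ and $D=-i\,d/dt$. The {\it quasi-energy operator} \cite{Howland, Yajima} is $M_\Lambda=D+H_\Lambda(\cdot)$ on $\ell^2(\Lambda;\hh)$. It is a self-adjoint block Jacobi matrix,
\begin{equation}\label{eq:M}
M_{[1,L]}=\begin{pmatrix} D+W_1+V_1 & S_1 & & \\ S_1^* & \ddots & \ddots & \\ & \ddots & \ddots & S_{L-1}\\ & & S_{L-1}^* & D+W_L+V_L\end{pmatrix},
\end{equation}
where $S_n$ and $W_n$ act on $\hh$ by multiplication. We also use $P_j$ for the evaluation map on $\ell^2(\Lambda;\hh)$.

Let $v_m$, $1\le m\le\ell|\Lambda|$, be an orthonormal eigenbasis of $U_\Lambda(T,0)$, with eigenvalues $e^{-iE_mT}$, $E_m\in[0,\Omega)$. The functions $\varphi_m(t)=e^{iE_mt}U_\Lambda(t,0)v_m$ are $T$-periodic and satisfy $M_\Lambda\varphi_m=E_m\varphi_m$. For each $t$ they form an orthonormal basis of $\ell^2(\Lambda;\C^\ell)$. Hence the functions $e^{iq\Omega t}\varphi_m$, $q\in\Z$, are an eigenbasis of $M_\Lambda$, and
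\begin{equation}\label{eq:floquet}
\sigma(M_\Lambda)=\bigcup_m(E_m+\Omega\Z),\qquad \sum_m\|P_n\varphi_m\|_\hh^2=\ell\quad\text{for all $n\in\Lambda$.}
\end{equation}
Define the eigenfunction correlator
\[
Q_\Lambda(j,k)=\sum_m\|P_j\varphi_m\|_\hh\,\|P_k\varphi_m\|_\hh\le\ell .
\]

\begin{prop}\label{prop:correlator}
With the sum taken over $j',k'\in\Lambda$ such that $|j'-j|\le1$ and $|k'-k|\le1$,
\[
\sup_{t,s}\|P_jU_\Lambda(t,s)P_k^*\|\le(1+2aT)\sum_{j',k'}Q_\Lambda(j',k').
\]
\end{prop}

\begin{proof}
Only the hopping terms contribute to the derivative of $|P_j\varphi_m(t)|^2$, so its modulus is at most $2a\sum_{j'}|P_{j'}\varphi_m(t)|^2$. A periodic function is bounded by its mean plus its variation over a period. Thus
\[
\sup_t|P_j\varphi_m(t)|^2\le(1+2aT)\sum_{j'}\|P_{j'}\varphi_m\|_\hh^2.
\]
Insert this into $U_\Lambda(t,s)=\sum_me^{-iE_m(t-s)}\varphi_m(t)\ip{\varphi_m(s),\cdot\,}$.
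\end{proof}

We will let the random parameters take values in $\HH=\{z\in\C:\im z\le0\}$. A scalar, vector or operator-valued function on $\HH^d$ is called {\it admissible} if it is bounded and continuous, and holomorphic in each variable in the interior of $\HH$ when the other variables are fixed.

A {\it damping} is a non-random sequence $\gamma=(\gamma_n)_{n\in\Lambda}$ with $0<\gamma_n\le2$, acting by multiplication. For $E\in\R$ and $\omega_n\in\HH^\ell$ put $B=M_\Lambda-E-i\gamma$. This is a bounded perturbation of $D$, and
\begin{equation}\label{eq:dissip}
\im\ip{By,y}=\ip{y,(\gamma-\im V)y}.
\end{equation}
Hence $G_\Lambda=B^{-1}$ exists and has norm at most $1/\min\gamma_n$. By the resolvent identity it is an admissible function of the $\omega_{n,\alpha}$. Its blocks $G_\Lambda(j,k)=P_jG_\Lambda P_k^*$ are operators on $\hh$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
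\section{An a priori bound} \label{sec:apriori}

For $\lambda\ge1$ let $z_\lambda=(-i\lambda,\ldots,-i\lambda)\in\HH^d$, and let $\pp_\lambda$ be the product of $d$ copies of the measure $\lambda\,dx/(\pi(\lambda^2+x^2))$. For admissible $F$ with values in a Hilbert space,
\begin{equation}\label{eq:poisson}
F(z_\lambda)=\int_{\R^d}F\,d\pp_\lambda,\qquad \log\|F(z_\lambda)\|\le\int_{\R^d}\log\|F\|\,d\pp_\lambda .
\end{equation}
These are the Poisson formula and Jensen's inequality for the half-plane, applied one variable at a time to $\ip{e,F}$ for unit vectors $e$. If $\rho$ is the joint law of any $d$ of the $\omega_{n,\alpha}$, then \eqref{eq:density} gives
\begin{equation}\label{eq:dominate}
\rho\le(b\lambda)^d\,\pp_\lambda .
\end{equation}

The next lemma is a several-variable version of the bound for dissipative operators used in \cite{AENSS}. It rests on Kolmogorov's argument for conjugate functions.

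\begin{lemma}\label{lem:kolm}
Let $Z$ be an admissible function on $\HH^d$ whose values are operators on a separable Hilbert space. Suppose that $\im\ip{u,Zu}\ge0$ and $|\ip{u,Z(z_1)u}|\le\kappa\|u\|^2$ for all $u$. Then, for $\rho$ as above and fixed Hilbert-Schmidt operators $X,Y$,
\[
\int\|XZY\|_2^{1/2}\,d\rho\le c\,b^d\,(\kappa\|X\|_2\|Y\|_2)^{1/2},
\]
where $c$ is a universal constant.
\end{lemma}

\begin{proof}
Let $F=\ip{u,Zu}$ and $\eps>0$. The function $(\eps-iF)^{1/2}$ is admissible, with real part at least $(|F|/2)^{1/2}$. Applying the Poisson formula and letting $\eps\to0$, we get $\int|F|^{1/2}d\pp_1\le(2\kappa)^{1/2}\|u\|$. Polarization, homogeneity and \eqref{eq:dominate} yield
\begin{equation}\label{eq:scalar}
\int|\ip{u,Zv}|^{1/2}\,d\rho\le 6b^d(\kappa\|u\|\|v\|)^{1/2}.
\end{equation}
Let $J$ be an orthogonal projection of finite rank, and let $\zeta,\zeta'$ be independent standard complex Gaussian vectors in its range. For fixed $Z$, the variable $|\ip{\zeta,XZY\zeta'}|$ has second moment $\|JXZYJ\|_2^2$ and fourth moment at most $4\|JXZYJ\|_2^4$. By H\"older's inequality, its moment of order $1/2$ is at least a universal multiple of $\|JXZYJ\|_2^{1/2}$. Now average \eqref{eq:scalar} over $u=X^*\zeta$ and $v=Y\zeta'$, whose mean square norms are at most $\|X\|_2^2$ and $\|Y\|_2^2$, and let $J$ increase to the identity.
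\end{proof}

The identity on $\hh$ is not Hilbert-Schmidt, so the lemma does not bound the Green function directly. This is where the finiteness of the period enters.

\begin{thm}[A priori bound]\label{thm:apriori}
For all $\Lambda$, $j,k\in\Lambda$, $E\in\R$ and all dampings, $G_\Lambda(j,k)$ is Hilbert-Schmidt and
\begin{equation}\label{eq:apriori}
\E\big(\|G_\Lambda(j,k)\|_2^{1/2}\big)\le K.
\end{equation}
\end{thm}

\begin{proof}
\underline{Step 1}: Reduction to a matrix. Let $\tilde U(t,s)$, $t\ge s$, be the propagator of $H_\Lambda(t)-E-i\gamma$, and $\mathcal U=\tilde U(T,0)$. For parameters in $\HH$ these are contractions, and $\|\mathcal U\|\le e^{-T\min\gamma_n}$. The proof of \eqref{eq:cone} applies, because $V-E-i\gamma$ generates diagonal contractions. So for $0\le s\le t\le T$,
\[
\|P_j\tilde U(t,s)P_k^*\|\le w(j-k):=\min\{1,e^{9aT-|j-k|}\}.
\]
Solving $B\psi=f$ by Duhamel's formula with $\psi(T)=\psi(0)$, we find that $G_\Lambda$ has the integral kernel
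\[
i\tilde U(t,s)1_{\{s<t\}}+i\tilde U(t,0)(1-\mathcal U)^{-1}\tilde U(T,s)
\]
with respect to $ds$ on $[0,T]$. Therefore
\[
\|G_\Lambda(j,k)\|_2\le T\sqrt\ell\,\Big(1+\sum_{m,m'\in\Lambda}w(j-m)\,w(m'-k)\,\|P_m(1-\mathcal U)^{-1}P_{m'}^*\|\Big).
\]
As $\sum_nw(n)^{1/2}\le CT$, it remains to prove
\begin{equation}\label{eq:monodromy}
\E\big(\|P_m(1-\mathcal U)^{-1}P_{m'}^*\|^{1/2}\big)\le C.
\end{equation}

\underline{Step 2}: Proof of \eqref{eq:monodromy}. Let $I$ consist of the at most six sites of $\Lambda$ within distance one of $\{m,m'\}$. Fix $\omega_n$ for $n\notin I$. The compression $Z$ of $i(1-\mathcal U)^{-1}$ to the sites $m,m'$ is an admissible function of $(\omega_n)_{n\in I}$. For $u$ supported on $\{m,m'\}$ put $x=(1-\mathcal U)^{-1}u$. Then
\begin{equation}\label{eq:realpart}
2\im\ip{u,Zu}=2\re\ip{u,x}=\|u\|^2+\|x\|^2-\|\mathcal Ux\|^2\ge0 .
\end{equation}

Now let $V_n=-i$ for all $n\in I$. Put $x(t)=\tilde U(t,0)x$ and $r(t)=\sum_{n\in I}|P_nx(t)|^2$. Since $\frac{d}{dt}\|x(t)\|^2\le-2r(t)$, equation \eqref{eq:realpart} gives $\int_0^Tr\,dt\le|\ip{u,x}|$. Moreover $\frac{d}{dt}|P_mx(t)|^2\ge-(2a+6)r(t)$, so that
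\[
|P_mx|^2\le r(t)+(2a+6)\int_0^1r\,ds\qquad\text{for $0\le t\le1$.}
\]
Integration over $t\in[0,1]$ gives $|P_mx|^2\le C|\ip{u,x}|$. The same holds for $m'$. Hence $|\ip{u,x}|^2\le C\|u\|^2|\ip{u,x}|$, that is, $|\ip{u,Z(z_1)u}|\le C\|u\|^2$. As $Z$ acts on a space of dimension at most $2\ell$, Lemma~\ref{lem:kolm} with $X=Y=1$ proves \eqref{eq:monodromy}.
\end{proof}

A consequence is the weak Wegner estimate
\begin{equation}\label{eq:wegner}
\PP\big(\dist(E,\sigma(M_\Lambda))\le\eps\big)\le K|\Lambda|^2\eps^{1/2},\qquad E\in\R,\ \eps>0.
\end{equation}
Indeed, we may assume $\eps\le1$ and take $\gamma\equiv\eps$. On the event in question, $(2\eps)^{-1/2}\le\|G_\Lambda\|^{1/2}\le\sum_{j,k}\|G_\Lambda(j,k)\|^{1/2}$, and Markov's inequality applies.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Dynamical localization} \label{sec:DL}

For $L\in\N$ define
\begin{equation}\label{eq:g}
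g(L)=\sup\ \E\big(\|G_{[1,L]}(L,1)\|_2^{1/6}\big).
\end{equation}
The supremum is over $E\in[0,\Omega]$, constant dampings $\gamma\equiv\eta\in(0,1]$, and all drives and distributions allowed in Theorem~\ref{thm:main} for the given $\ell,a,b,T$. This class of models is invariant under translations and reflections of $\Z$. So $g(L)$ controls both end-to-end Green functions of any interval of $L$ sites. By Theorem~\ref{thm:apriori}, $g(L)\le K$.

The following is a finite volume criterion in the spirit of \cite{ASFH}. Its threshold does not depend on the length. This is essential, since we will only be able to show very slow decay of $g$ at first.

\begin{thm}[Finite volume criterion]\label{thm:criterion}
There is $C_0=C_0(\ell,a,b)$ with the following property. If
\begin{equation}\label{eq:criterion}
C_0\,g(L_0)\le e^{-1}
\end{equation}
for some $L_0\in\N$, then the conclusions of Theorem~\ref{thm:main} hold with $\xi=KL_0^2$.
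\end{thm}

\begin{proof}
\underline{Step 1}: Decay at fixed quasi-energy. For $1<n<L$, two applications of the resolvent identity give
\[
G_{[1,L]}(L,1)=G_{[n+1,L]}(L,n+1)S_n^*\cdot G_{[1,L]}(n,n)\cdot S_{n-1}^*G_{[1,n-1]}(n-1,1)=:XZY.
\]
The Hilbert-Schmidt operators $X$ and $Y$ are independent and do not involve $\omega_n$. As a function of $\omega_n$, $Z$ is admissible. Using \eqref{eq:dissip} for $y=G_{[1,L]}P_n^*u$, we see that $\im\ip{u,Zu}\ge0$, and that $\im\ip{u,Zu}\ge\|Zu\|^2$ when $V_n=-i$. Thus $\|Z(z_1)\|\le1$. We integrate over $\omega_n$ first, by Lemma~\ref{lem:kolm} and Jensen's inequality, and obtain
\[
g(L'+L''+1)\le C_0\,g(L')\,g(L''),\qquad L',L''\in\N .
\]
This defines $C_0$. Under \eqref{eq:criterion} we have $g(L+L_0+1)\le e^{-1}g(L)$, and so
\begin{equation}\label{eq:gdecay}
g(L)\le Ke^{-L/(L_0+1)}.
\end{equation}

\underline{Step 2}: Decay of the correlator. We pass to all quasi-energies at once by a two-box argument, compare \cite{ETV}. Let $j,k\in\Lambda$ with $d=|j-k|\ge3$. Put
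\[
R=\lfloor(d-1)/2\rfloor,\qquad \eta=e^{-R/(2(L_0+1))},\qquad \Lambda_n=[n-R,n+R]\cap\Lambda .
\]
Then $\Lambda_j$ and $\Lambda_k$ are disjoint, and $g(R)\le K\eta^2$. We use the damping $\gamma\equiv\eta$ and call $\omega$ {\it good} if the following hold.
\begin{itemize}
\item[(a)] For all $E\in\eta\Z\cap[0,\Omega]$ and $n\in\{j,k\}$, the operators $G_{[n+1,n+R]}(n+1,n+R)$ and $G_{[n-R,n-1]}(n-1,n-R)$ have norm at most $\eta$.
\item[(b)] $\dist(\sigma(M_{\Lambda_j}),\sigma(M_{\Lambda_k}))>2\eta^{1/2}$.
\end{itemize}
Condition (a) fails with probability at most $4(1+\Omega/\eta)\eta^{-1/6}g(R)\le K\eta^{5/6}$. The two spectra in (b) are independent and $\Omega$-periodic, with at most $\ell d$ points per period. By \eqref{eq:wegner}, (b) fails with probability at most $Kd^3\eta^{1/4}$.

Let $\omega$ be good, and let $\varphi=\varphi_m$ be one of the eigenfunctions of $M_\Lambda$ from Section~\ref{sec:quasi}. Choose $E\in\eta\Z\cap[0,\Omega]$ with $|E-E_m|\le\eta$. By (b), $\|G_{\Lambda_n}\|\le\eta^{-1/2}$ at this $E$ for at least one $n\in\{j,k\}$. For this $n$ we use
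\begin{multline*}
(M_{\Lambda_n}-E-i\eta)\varphi|_{\Lambda_n}=(E_m-E-i\eta)\varphi|_{\Lambda_n}\\
-P_{n+R}^*S_{n+R}P_{n+R+1}\varphi-P_{n-R}^*S_{n-R-1}^*P_{n-R-1}\varphi,
\end{multline*}
where a boundary term is omitted if $n\pm(R+1)\notin\Lambda$. If the right boundary term is present, then
\[
G_{\Lambda_n}(n,n+R)=-G_{\Lambda_n}(n,n)\,S_n\,G_{[n+1,n+R]}(n+1,n+R)
\]
has norm at most $a\eta^{1/2}$ by (a). The left end is treated in the same way. Applying $P_nG_{\Lambda_n}$, we conclude that
\[
\|P_n\varphi\|_\hh\le C\eta^{1/2}\Big(\sum_{|n'-n|\le R+1}\|P_{n'}\varphi\|_\hh^2\Big)^{1/2}.
\]
Split the sum defining $Q_\Lambda(j,k)$ according to whether $n=j$ or $n=k$. The Cauchy-Schwarz inequality and \eqref{eq:floquet} give $Q_\Lambda(j,k)\le C(d\eta)^{1/2}$ for good $\omega$. For all other $\omega$ we use $Q_\Lambda\le\ell$. Hence
\[
\E(Q_\Lambda(j,k))\le K(1+d)^3e^{-d/(16(L_0+1))},
\]
which is trivially true for $d<3$ as well.

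By Proposition~\ref{prop:correlator}, the left-hand side of \eqref{eq:DL} is at most $\min\{1,KL_0^3e^{-d/(64L_0)}\}$. Now use $\min\{1,x\}\le x^\tau$ with $\tau=1/\log_2(KL_0^3)$. This proves \eqref{eq:DL} with $\xi=64L_0/\tau$, and thus with $\xi=KL_0^2$ for a larger $K$.

\underline{Step 3}: The spectrum. Let $\Lambda$ be arbitrary and $\mathcal U=U_\Lambda(T,0)$, where $T$ is any period of the drive. By \eqref{eq:DL}, almost surely
\begin{equation}\label{eq:as}
\sum_je^{|j-k|/(2\xi)}\sup_{m\in\Z}\|P_j\mathcal U^mP_k^*\|<\infty\qquad\text{for all $k\in\Lambda$.}
\end{equation}
Let $u$ be a canonical basis vector and $u_c$ its component in the continuous subspace of $\mathcal U$. Then
\[
\|u_c\|^2=\ip{\mathcal U^mu_c,\mathcal U^mu}\le\|1_{\{|j|\le N\}}\mathcal U^mu_c\|+\|1_{\{|j|>N\}}\mathcal U^mu\|.
\]
The Ces\`aro mean in $m$ of the first term tends to zero by Wiener's theorem. By \eqref{eq:as}, the second term tends to zero as $N\to\infty$, uniformly in $m$. So $u_c=0$, and $\mathcal U$ has pure point spectrum.

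The projection of $u$ onto the eigenspace for $e^{i\theta}$ is the Ces\`aro limit of $e^{-im\theta}\mathcal U^mu$, and therefore decays exponentially by \eqref{eq:as}. These projections span a dense subspace of the eigenspace. The Gram-Schmidt procedure gives the required basis.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Applications} \label{sec:app}

\subsection{Continuation beyond the support} \label{sec:cut}

We come to the argument which takes the place of the Zariski closure in \cite{CS}. A bounded martingale must have a small increment somewhere. At such a site $n$, the conditional mean of a scattered wave is nearly constant as $\omega_n$ varies according to its distribution. Being bounded and holomorphic, it must have nearly the same value at $\omega_n=z_\lambda$, where the chain is almost cut. The wave in the cut chain is a unit vector, and a mean of unit vectors can be close to a unit vector only if most of them are.

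The martingale is modeled on the one in the proof of F\"urstenberg's theorem, see \cite{BL}. The continuation is the classical two-constants theorem. Uniqueness from boundary values on a set of positive measure, in the energy variable, is also central to Kotani theory \cite{Kotani}.

\begin{lemma}\label{lem:cut}
Let $\Psi$ be a measurable function of the real parameters $(\omega_n)_{n\in\Lambda}$ with values in the unit sphere of a separable Hilbert space. Let $I\subset\Lambda$ have $N\ge1$ elements. Assume for each $n\in I$:
\begin{itemize}
\item[(i)] For fixed real $\omega_m$, $m\ne n$, $\Psi$ extends to an admissible function of $\omega_n\in\HH^\ell$ with $\|\Psi\|\le1$.
\item[(ii)] There are a unit vector $\Psi^n$ and a number $\beta_n$, both measurable functions of $(\omega_m)_{m<n}$ only, such that $\|\Psi|_{\omega_n=z_\lambda}-\Psi^n\|\le\beta_n\lambda^{-1/2}$ for all $\lambda\ge1$.
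\end{itemize}
Then there is a non-random $n\in I$ such that, for all $\lambda\ge1$ and with $\theta=(b\lambda)^{-\ell}$,
\begin{equation}\label{eq:cut}
\E\big(\|\Psi-\Psi^n\|^2\big)\le4N^{-\theta/2}+4\lambda^{-1/4}\,\E\big(\beta_n^{1/2}\big).
\end{equation}
\end{lemma}

\begin{proof}
Let $\Phi_n=\E(\Psi\,|\,\omega_m,\,m\le n)$. The increments of this martingale are orthogonal, so $\sum_n\E(\|\Phi_n-\Phi_{n-1}\|^2)\le1$. Choose $n\in I$ with
\begin{equation}\label{eq:increment}
\E(\|\Phi_n-\Phi_{n-1}\|)\le N^{-1/2}.
\end{equation}
Fix $(\omega_m)_{m<n}$. For $z\in\HH^\ell$ let $h(z)$ be the average of $\Psi|_{\omega_n=z}$ over $(\omega_m)_{m>n}$. By (i), $h$ is admissible and $\|h\|\le1$. We have $\Phi_n=h(\omega_n)$, while $\Phi_{n-1}$ is a constant vector. Let $\rho$ be the law of $\omega_n$.

The function $F=(h-\Phi_{n-1})/2$ satisfies $\log\|F\|\le0$. By \eqref{eq:dominate}, $\pp_\lambda\ge\theta\rho$. So \eqref{eq:poisson} and the concavity of the logarithm give
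\[
\log\|F(z_\lambda)\|\le\int\log\|F\|\,d\pp_\lambda\le\theta\int\log\|F\|\,d\rho\le\theta\log\int\|F\|\,d\rho .
\]
Exponentiate and average over $(\omega_m)_{m<n}$. Since $\theta\le1$, Jensen's inequality and \eqref{eq:increment} show that
\[
\E(\|h(z_\lambda)-\Phi_{n-1}\|)\le2N^{-\theta/2}.
\]
On the other hand, (ii) implies
\[
\|h(z_\lambda)-\Psi^n\|\le\min\{2,\beta_n\lambda^{-1/2}\}\le2\beta_n^{1/2}\lambda^{-1/4}.
\]
Finally, $\Psi$ and $\Psi^n$ are unit vectors and $\Psi^n$ depends only on $(\omega_m)_{m<n}$. Therefore
\[
\E\big(\|\Psi-\Psi^n\|^2\big)=2\re\E\big(\ip{\Psi^n,\Psi^n-\Psi}\big)=2\re\E\big(\ip{\Psi^n,\Psi^n-\Phi_{n-1}}\big)\le2\,\E(\|\Psi^n-\Phi_{n-1}\|).
\]
The last three displays give \eqref{eq:cut}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}} \label{sec:proof}

In view of Theorem~\ref{thm:criterion}, the main result follows from

\begin{thm}\label{thm:initial}
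Condition \eqref{eq:criterion} holds for some $L_0\le e^K$.
\end{thm}

\begin{proof}
Let $\Lambda=[1,L]$ with $L\ge3$. Fix a model, $E$ and $\eta$ as in \eqref{eq:g}. Write $G^0$, $G^1$ and $G^2$ for the resolvents with the dampings $\eta$, $\eta+1_{\{1\}}$ and $\eta+1_{\{1,L\}}$, respectively. Below, $\gamma$ and $B$ refer to the last of these, which describes a chain open at both ends.

\underline{Step 1}: Each incoming wave is reflected. Let $f\in\hh$ be a non-random unit vector, and set
\[
\psi=G^2\gamma^{1/2}P_1^*f,\qquad\Psi=P_1^*f+2i\gamma^{1/2}\psi .
\]
One may think of $\Psi$ as the outgoing wave. Since $B\psi=\gamma^{1/2}P_1^*f$, equation \eqref{eq:dissip} gives
\begin{equation}\label{eq:unitary}
\|\Psi\|^2=1+4\ip{\psi,\gamma\psi}-4\im\ip{B\psi,\psi}=1+4\ip{\psi,(\im V)\psi}.
\end{equation}
Thus $\|\Psi\|=1$ for real parameters, and assumption (i) of Lemma~\ref{lem:cut} holds.

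For $n\in I=[2,L-1]$, let $\psi^n=G^1_{[1,n-1]}\gamma^{1/2}P_1^*f$, extended by zero to $\Lambda$, and let $\Psi^n=P_1^*f+2i\gamma^{1/2}\psi^n$. This vector depends only on $(\omega_m)_{m<n}$. It has norm one, by \eqref{eq:unitary} for the interval $[1,n-1]$. The difference $y=\psi^n-\psi$ satisfies
\[
By=P_n^*v,\qquad v=S_{n-1}^*P_{n-1}\psi^n .
\]
If $V_n=-i\lambda$ and all other parameters are real, then \eqref{eq:dissip} yields
\[
\|\gamma^{1/2}y\|^2\le\|v\|\|P_ny\|-\lambda\|P_ny\|^2\le\frac{\|v\|^2}{4\lambda}.
\]
So (ii) holds with $\beta_n=\|v\|\le2a\|G^1_{[1,n-1]}(n-1,1)\|$. Theorem~\ref{thm:apriori} gives $\E(\beta_n^{1/2})\le K$.

Now $P_L\Psi^n=0$, whereas $P_L\Psi=2i(1+\eta)G^2(L,1)f$. In particular $\|G^2(L,1)\|\le1/2$, and Lemma~\ref{lem:cut} shows that
\begin{equation}\label{eq:onewave}
\E\big(\|G^2(L,1)f\|^2\big)\le\delta:=(L-2)^{-\theta/2}+K\lambda^{-1/4}
\end{equation}
for every unit vector $f$ and every $\lambda\ge1$.

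\underline{Step 2}: Summation over channels. Consider the orthonormal basis $f_{q,\alpha}(t)=e^{iq\Omega t}e_\alpha$ of $\hh$, where $q\in\Z$ and $e_1,\ldots,e_\ell$ is the standard basis of $\C^\ell$. For $f=f_{q,\alpha}$, the identity $P_LG^2BP_1^*f=0$ reads
\[
G^2(L,1)(q\Omega+W_1+V_1-E-i\gamma_1)f+G^2(L,2)S_1^*f=0.
\]
Hence
\[
|q|\,\|G^2(L,1)f_{q,\alpha}\|\le Y:=\Omega^{-1}\big(a+\|V_1\|+\pi+2+a\|G^2(L,2)\|\big).
\]
By \eqref{eq:density} and Theorem~\ref{thm:apriori}, $\E(Y^{1/2})\le K$. For any $N\in\N$,
\[
\|G^2(L,1)\|_2^2\le\sum_{|q|\le N}\sum_{\alpha}\|G^2(L,1)f_{q,\alpha}\|^2+\frac{2\ell\,Y^2}{N}.
\]
Taking fourth roots and using \eqref{eq:onewave}, we get
\begin{equation}\label{eq:open}
\E\big(\|G^2(L,1)\|_2^{1/2}\big)\le(3\ell N\delta)^{1/4}+KN^{-1/4}.
\end{equation}

\underline{Step 3}: Closing the ends. The resolvent identity gives
\[
G^0(L,1)=G^1(L,1)\big(1-iG^0(1,1)\big),\qquad G^1(L,1)=\big(1-iG^1(L,L)\big)G^2(L,1).
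\]
We apply H\"older's inequality to the resulting product of three factors. By Theorem~\ref{thm:apriori} and \eqref{eq:open},
\[
g(L)\le K\big((N\delta)^{1/4}+N^{-1/4}\big)^{1/3},
\]
with $K$ independent of $N$, $\lambda$ and $L$. If $\delta\le2N^{-2}$, this gives $g(L)\le2KN^{-1/12}$.

Choose $N$, bounded by a power of $T$, such that $2C_0KN^{-1/12}\le e^{-1}$. Next choose $\lambda$, a power of $T$, such that the second term of $\delta$ is at most $N^{-2}$. The first term of $\delta$ is at most $N^{-2}$ if
\[
L=L_0:=2+\big\lceil N^{4(b\lambda)^\ell}\big\rceil .
\]
Then \eqref{eq:criterion} holds, and $\log L_0$ is bounded by a power of $T$. All of these powers depend only on $\ell,a,b$.
\end{proof}

\subsection{Low frequencies} \label{sec:slow}

The examples in this and the next subsection have $\ell=a=1$ and $W_n=0$. A {\it pulse} is a measurable function $u:[0,\tau]\to\C$ with $|u|\le1$. Let $U^u$ be the propagator from time $0$ to time $\tau$ of
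\[
\begin{pmatrix}\omega&u(t)\\ \overline{u(t)}&\omega'\end{pmatrix}.
\]
The {\it error} of the pulse is the supremum of $|U^u_{11}|=|U^u_{22}|$ over $\omega,\omega'$ in the support of the single-site distribution.

Each pulse defines a drive of period $T=2\tau$. In the first half of the period, $S_n$ runs through $u$ for even $n$ and vanishes for odd $n$. In the second half, even and odd are interchanged. Let $e_x$, $x\in\Z$, be the canonical basis. If the error is $\eps$, then each half period exchanges the basis vectors of the coupled pairs, up to phases and up to $2\eps$ in norm. Consequently,
\begin{equation}\label{eq:pump}
|\ip{e_{x+2m},U_\Z(mT,0)e_x}|\ge1-4m\eps\qquad\text{for even $x$ and $m\in\N$.}
\end{equation}

\begin{prop}\label{prop:slow}
Let the $\omega_n$ be uniformly distributed in $[-\frac1{20},\frac1{20}]$. For each $k\in\N$ there is a drive as above, with $T=5^k\pi$, such that the left-hand side of \eqref{eq:pump} is almost surely at least $1/2$ for $m=\lfloor e^{3^k}/8\rfloor$. For large $k$, the bound \eqref{eq:DL} can therefore only hold with $\xi\ge\exp(T^{2/3})$.
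\end{prop}

\begin{proof}
We iterate a five-pulse sequence of the type introduced in \cite{GSHV}. Let $u$ have error $\eps$ and write $U=U^u$. Replacing $u$ by $e^{-i\phi}u$ multiplies $U_{21}$ by $e^{i\phi}$ and $U_{12}$ by $e^{-i\phi}$, and leaves the diagonal unchanged. Apply five such pulses in succession, with phases $\phi_1,\ldots,\phi_5$ whose differences $d_j=\phi_j-\phi_{j+1}$ are
\[
(d_1,d_2,d_3,d_4)=(\pi/3,\,5\pi/3,\,2\pi/3,\,0).
\]
The $(1,1)$ entry of the product is a sum of $16$ terms, each with an odd number of diagonal factors. The five terms with one diagonal factor add up to
\[
(U_{12}U_{21})^2\Big[U_{11}\big(e^{i(d_2+d_4)}+e^{i(d_1+d_4)}+e^{i(d_1+d_3)}\big)+U_{22}\,e^{i(d_1+d_4)}\big(e^{id_2}+e^{id_3}\big)\Big]=0 .
\]
So the new pulse has error at most $11\eps^3$.

Start from $u=1$ on $[0,\pi/2]$. By Duhamel's formula its error satisfies $\eps_0\le\pi/40$, so that $\sqrt{11}\,\eps_0<e^{-1}$. After $k$ iterations the pulse has length $5^k\pi/2$ and error at most $e^{-3^k}$. The first claim now follows from \eqref{eq:pump}. Then \eqref{eq:DL} forces $\xi\ge m$, and the second claim holds because $\log3/\log5>2/3$.
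\end{proof}

Thus a slowly driven chain can look delocalized on very large scales, which may account for the numerical observations in \cite{Wauters}. We do not know the optimal exponent $p$ in Theorem~\ref{thm:main}.

\subsection{Other types of randomness and driving} \label{sec:other}

For the static models in \cite{CKM, KLS, CS}, two points in the support of the single-site distribution are enough for localization. For driven chains they are not.

\begin{prop}\label{prop:bernoulli}
There is a bounded periodic drive such that $U_\Z(T,0)$ has purely absolutely continuous spectrum for every $\omega\in\{-1,1\}^\Z$.
\end{prop}

\begin{proof}
Let $u$ take the values $1$, $-1$ and $1/\sqrt3$ on consecutive intervals of lengths $\pi/(2\sqrt2)$, $\pi/(2\sqrt2)$ and $\pi\sqrt3/2$. Up to a multiple of the identity, the two-site Hamiltonian is $\kappa\sigma^z+u\sigma^x$, with Pauli matrices $\sigma^x,\sigma^z$ and $\kappa\in\{0,\pm1\}$. For $\kappa=0$ the first two pieces cancel and the third gives $-i\sigma^x$. For $\kappa=\pm1$ the first two pieces give $-\frac12(\kappa\sigma^z-\sigma^x)(\kappa\sigma^z+\sigma^x)=-\kappa\sigma^z\sigma^x$, and the third gives $-1$.

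So the pulse has error zero. Up to phases, $U_\Z(T,0)$ maps $e_x$ to $e_{x+2}$ for even $x$ and to $e_{x-2}$ for odd $x$. It is therefore unitarily equivalent to a direct sum of two bilateral shifts.
\end{proof}

If we keep \eqref{eq:density} but give up periodicity, localization is no longer to be expected, since the drive could be a source of noise. Lemma~\ref{lem:cut} still limits the transport. Let $\chi_+$ and $\chi_-$ be the projections onto the sites $n\ge1$ and $n\le0$.

\begin{thm}\label{thm:aperiodic}
Assume \eqref{eq:bounded} and \eqref{eq:density}, with arbitrary dependence of $A(t)$ on time. Then, for $t\ge3$,
\begin{equation}\label{eq:subballistic}
\E\big(\|\chi_+U_\Z(t,0)\chi_-\|_2^2\big)\le\frac{C\,t}{(\log t)^{1/(8\ell)}}.
\end{equation}
\end{thm}

The left-hand side is the mean number of fermions on the right half-line at time $t$, if initially the left half-line is filled and the right one is empty. For models which are translation invariant in law it equals $\sum_{j\ge1}j\,\E(\|P_jU_\Z(t,0)P_0^*\|_2^2)$, so ballistic motion is excluded. Only the power of the logarithm could be improved. Indeed, for the drives of Proposition~\ref{prop:slow} and $t=mT$, the left-hand side is at least $m/4$, which exceeds $t/(\log t)^{3/2}$ for large $k$.

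\begin{proof}
Let $r=\lceil9at\rceil$ and $N=\lceil\sqrt t\,\rceil$. Let $\chi$ be the projection onto $[-r,0]$, which has rank $\nu=\ell(r+1)$. By \eqref{eq:cone}, replacing $\chi_-$ by $\chi$ changes the left-hand side of \eqref{eq:subballistic} by at most $C$. By Fatou's lemma we may then replace $\Z$ by a finite interval $\Lambda\supset[-r,N]$.

We apply Lemma~\ref{lem:cut} in the space of Hilbert-Schmidt operators, with $I=[1,N]$ and
\[
\Psi=\nu^{-1/2}U_\Lambda(t,0)\chi,\qquad\Psi^n=\nu^{-1/2}U^n(t,0)\chi .
\]
Here $U^n$ is the propagator on $\Lambda\cap(-\infty,n)$, extended by zero. Assumption (i) holds because $U_\Lambda(t,0)$ is entire in the parameters and a contraction on $\HH$.

For (ii), let $V_n=-i\lambda$ and $y(s)=(U^n(s,0)-U_\Lambda(s,0))\chi$. Then $y(0)=0$ and $iy'=H_\Lambda y-P_n^*v$, where $v(s)=S_{n-1}(s)^*P_{n-1}U^n(s,0)\chi$ satisfies $\|v\|_2^2\le a^2\ell$. Hence
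\[
\frac{d}{ds}\|y\|_2^2\le2\|v\|_2\|P_ny\|_2-2\lambda\|P_ny\|_2^2\le\frac{a^2\ell}{2\lambda}.
\]
This is (ii) with $\beta_n^2=a^2\ell t/(2\nu)\le C$.

The rows in $[1,N]$ contribute at most $\ell N$ to the squared Hilbert-Schmidt norm, and $\Psi^n$ vanishes in all later rows. Therefore
\[
\E\big(\|\chi_+U_\Lambda(t,0)\chi\|_2^2\big)\le\ell N+Ct\big(N^{-\theta/2}+\lambda^{-1/4}\big).
\]
With $\lambda=(\log t)^{1/(2\ell)}$ we have $N^{-\theta/2}\le\exp(-\frac14b^{-\ell}\sqrt{\log t})$, and \eqref{eq:subballistic} follows.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Charge pumps and the driven XY chain} \label{sec:XY}

No quasi-energy is excluded in Theorem~\ref{thm:main}. For this reason it carries over to many-body systems whose one-particle Hamiltonian is $H(t)$.

Consider first non-interacting fermions on $\Z$, with initial one-particle density matrix $0\le\varrho\le1$. The net charge which has passed through the bond $(0,1)$ up to time $t$ is
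\[
\mathcal Q_\varrho(t)=\tr\big(\varrho\,(U^*\chi_+U-\chi_+)\big),\qquad U=U_\Z(t,0).
\]

\begin{thm}\label{thm:charge}
Under the assumptions of Theorem~\ref{thm:main}, $\E\big(\sup_{t,\varrho}|\mathcal Q_\varrho(t)|\big)\le C\xi^2$. In particular, the average charge pumped per cycle tends to zero almost surely, for all initial states.
\end{thm}

\begin{proof}
We have $U^*\chi_+U-\chi_+=U^*(\chi_+U\chi_--\chi_-U\chi_+)$. Its trace norm is at most $\ell\sum_{j\ge1,\,k\le0}(\|P_jUP_k^*\|+\|P_kUP_j^*\|)$. Now sum \eqref{eq:DL}.
\end{proof}

Theorems~\ref{thm:main} and \ref{thm:charge} apply to the Rice-Mele pump with uniformly distributed on-site disorder, the model of \cite{Wauters, GTFA}. On the infinite chain it has neither continuous Floquet spectrum nor a steady current, at any finite period and any non-zero disorder. This is consistent with Thouless' quantization \cite{Thouless}, where the limit $T\to\infty$ is taken at a fixed number of cycles.

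Next consider the driven isotropic XY chain on $\bigotimes_{j=1}^n\C^2$,
\begin{equation}\label{eq:XY}
\mathbf H_n(t)=\sum_{j=1}^{n-1}\mu_j(t)\big(\sigma_j^x\sigma_{j+1}^x+\sigma_j^y\sigma_{j+1}^y\big)+\sum_{j=1}^n(\nu_j+w_j(t))\sigma_j^z .
\end{equation}
Let $\mathbf U_n(t)$ be its propagator from time $0$, and $\tau_t(X)=\mathbf U_n(t)^*X\mathbf U_n(t)$. For the static chain, the following bound is due to Hamza, Sims and Stolz \cite{HSS}, and we use their argument.

\begin{thm}\label{thm:LR}
Let $\mu_j$ and $w_j$ be real, measurable, $T$-periodic and uniformly bounded, and let the $\nu_j$ satisfy \eqref{eq:density}. There are $C',\xi<\infty$, independent of $n$, such that
\[
\E\left(\sup_{t\in\R}\|[\tau_t(X),Y]\|\right)\le C'\|X\|\|Y\|e^{-(k-j)/\xi}
\]
whenever $j<k$, $X$ acts only on the spin $j$, and $Y$ acts only on the spins in $[k,n]$.
\end{thm}

\begin{proof}
Let $\sigma_m^-=\frac12(\sigma_m^x-i\sigma_m^y)$ and $c_m=\sigma_1^z\cdots\sigma_{m-1}^z\sigma_m^-$. These Jordan-Wigner operators satisfy the canonical anticommutation relations. Up to a scalar, $\mathbf H_n(t)=\sum_{m,m'}H(t)_{mm'}c_m^*c_{m'}$, where $H(t)$ is given by \eqref{eq:model} with $\ell=1$, $S_m=-2\mu_m$, $W_m=2w_m$ and $\omega_m=2\nu_m$. Theorem~\ref{thm:main} applies to $H(t)$, and the Heisenberg equation gives
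\[
\tau_t(c_m)=\sum_{m'}U_{[1,n]}(t,0)_{mm'}\,c_{m'} .
\]
For $m'<k$, both $c_{m'}$ and $c_{m'}^*$ commute with $Y$. So the commutators of $\tau_t(c_m)$ and $\tau_t(c_m^*)$ with $Y$ have norm at most $2\|Y\|\eps_m$, where
\[
\eps_m=\sum_{m'\ge k}\sup_t|U_{[1,n]}(t,0)_{mm'}|.
\]
We have $\sigma_m^z=2c_m^*c_m-1$ and $\sigma_j^-=\sigma_1^z\cdots\sigma_{j-1}^zc_j$. Moreover, $X$ is a linear combination of $1$, $\sigma_j^z$, $\sigma_j^-$ and $(\sigma_j^-)^*$, with coefficients of modulus at most $\|X\|$. The Leibniz rule therefore gives
\[
\|[\tau_t(X),Y]\|\le24\|X\|\|Y\|\sum_{m\le j}\eps_m ,
\]
and the claim follows from \eqref{eq:DL}.
\end{proof}

Our results do not cover the driven version of the {\it anisotropic} chain studied in \cite{CS}. There the random field enters the blocks as $\nu_j\sigma^z$. This matrix is indefinite, so that a complex value of $\nu_j$ damps one component and amplifies the other. The contraction property \eqref{eq:unitary} is then lost, and another way of continuing beyond the support of the distribution would be needed.

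\end{document}
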